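\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Set-up}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\OO}{\mathcal O}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\BB}{\mathbf B^0}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\dv}{div}

\title{Abundance in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
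\subjclass[2020]{14E30, 14C20, 14G17, 14G45}
\keywords{Abundance, mixed characteristic, positive characteristic, stable sections}

\begin{document}

\begin{abstract}
For klt pairs with a log resolution, in any dimension and any positive or mixed characteristic, we prove that a nef and abundant log canonical divisor is semi-ample. Combined with abundance in characteristic zero, this proves the abundance conjecture for such pairs in mixed characteristic, and for all smooth minimal varieties in characteristic $p$ that lift to characteristic zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $\Lambda$ is either a perfect field of positive characteristic, or a Dedekind domain of characteristic zero whose residue fields at maximal ideals are perfect of positive characteristic. Examples are $\overline{\mathbb F}_p$, $\mathbb Z$ and $\mathbb Z_p$. A pair $(X,B)/U$ has rational boundary and is projective over a quasi-projective $\Lambda$-scheme $U$. It has \emph{mixed characteristic} if $X_{\Qq}\neq\emptyset$.

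\begin{conj}[Abundance]\label{conj}
Let $(X,B)/U$ be a klt pair. If $K_X+B$ is nef$/U$, then it is semi-ample$/U$.
\end{conj}

Over fields of characteristic zero, Liu \cite{Liu26} showed that nonvanishing implies abundance, and a preprint of OpenAI \cite{Ope26} proves abundance in all dimensions. This leaves positive and mixed characteristic, where the literature concerns dimension at most three. Bernasconi, Brivio and Stigant \cite{BBS24} proved Conjecture~\ref{conj} for threefolds of mixed characteristic with residue characteristics $p>5$, and Bernasconi, Witaszek and Xu \cite{BWX26} proved it for threefolds over perfect fields of characteristic $p>42$. Here we treat mixed characteristic with no restriction on the dimension or on the primes.

\begin{thm}\label{main1}
Let $(X,B)/U$ be a klt pair of mixed characteristic which has a log resolution. If $K_X+B$ is nef$/U$, then it is semi-ample$/U$.

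In particular, Conjecture~\ref{conj} holds in mixed characteristic when $X$ is regular and $B$ has simple normal crossing support.
\end{thm}

Only the pair itself has to be resolved. The fibers of characteristic $p$ may be arbitrarily singular, reducible or nonreduced. The case of good reduction already gives abundance for a large class of varieties in characteristic $p$.

\begin{cor}\label{lift}
Let $X_0$ be a smooth projective variety over a perfect field of characteristic $p>0$. Assume that $X_0$ is the closed fiber of a smooth projective scheme over a discrete valuation ring of characteristic zero. If $K_{X_0}$ is nef, then it is semi-ample.
\end{cor}

These two statements use \cite{Ope26}, and they use it only for the generic fiber of $X\to U$. They are consequences of the next theorem, which is independent of \cite{Ope26} and also holds in equal characteristic $p$. A nef$/U$ divisor is \emph{abundant} if its Iitaka dimension and numerical dimension agree on the generic fiber.

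\begin{thm}\label{main2}
Let $(X,B)/U$ be a klt pair which has a log resolution. If $K_X+B$ is nef$/U$ and abundant, then it is semi-ample$/U$.
\end{thm}

In characteristic zero this is Kawamata's theorem \cite{Kaw85,Fuj11}. Its proofs depend on Kodaira-type vanishing or Hodge theory. For threefolds in characteristic $p>5$ see \cite{Wal17,DW19}. We do not prove Conjecture~\ref{conj} for all varieties in characteristic $p$: for a smooth minimal variety, Theorem~\ref{main2} reduces it to the equality $\kappa=\nu$.

\subsection*{Structure of the paper}
Section~\ref{s:sketch} outlines the argument, and Section~\ref{s:prelim} lists the results that we quote. Section~\ref{s:red} passes to a complete local base. Section~\ref{s:stable} develops the required properties of stable sections, and Section~\ref{s:sep} uses them to separate pairs of points. Section~\ref{s:equiv} studies the equivalence relation generated by curves of degree zero, and Section~\ref{s:closed} deduces semi-ampleness on the closed fiber. The main theorems are proved in Section~\ref{s:main}. Sections~\ref{s:app} and~\ref{s:final} contain applications and remarks.

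\section{Sketch of the proof of the main theorems}\label{s:sketch}

Suppose for this section that $X$ is smooth of dimension $d$ over a field of characteristic $p$, and that $L=K_X$ is nef and abundant. Then $L$ is birationally the pullback of a nef and big divisor $N$ on a variety $Z$. Write $x\sim y$ if $x$ and $y$ are joined by a chain of curves of $L$-degree zero. The classes of $\sim$ should be the fibers of the morphism defined by $L$, but a priori they are not even closed.

\subsection*{Separation after a small perturbation}
Write $N\sim_{\Qq}A+E_Z$ with $A$ ample and $E_Z\geq0$, and fix a small $\epsilon>0$. Give a section $s$ the weight
\[
w(s)=\ord_xs+\ord_ys.
\]
If $x\not\sim y$, a count of sections shows that multiples of $cN-\epsilon E_Z$ are generated, for $c\gg0$, by sections of large weight.

\subsection*{Removing the perturbation}
Fix a sufficiently ample $H$, and suppose that $M$ is generated by sections of weight at least $m$, where $M-H$ is nef. Since $\epsilon$ is small, the divisor $M+K_X+cL$ is generated by Frobenius traces of monomials in these sections and in those of the previous paragraph. Weights add in a monomial, and the trace costs at most $2d$ after normalization. So $M+(1+c)L$ is generated by sections of weight at least $m+1$. Thus $m(1+c)L+H$ has a section which vanishes to order $m$ at $x$ and does not vanish at $y$, where $H$ is independent of $m$.

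The sum of the two orders is what makes this induction close. The sections of high order at $x$ alone have base points, and these cannot be controlled from one step to the next. In mixed characteristic we replace the Frobenius trace by the stable sections of \cite{BMP+23}, and the expansion into monomials by a Koszul complex.

\subsection*{From separation to semi-ampleness}
Such sections cannot exist if $x\sim y$. So both $\sim$ and its complement are countable unions of constructible sets, and it follows that $\sim$ is closed. The same sections give a uniform Seshadri bound for $L$. Repeating the argument on $\PP(\OO\oplus\OO(L))$ shows that $L$ is torsion on each class. Semi-ampleness then follows from theorems of Keel, Koll\'ar and Cascini--Tanaka.

\subsection*{Relation to earlier work}
Iterating against a fixed auxiliary divisor is an idea of Siu \cite{Siu98}. Lemma~\ref{sum} is a form of the summation formula of Musta\c{t}\u{a} \cite{Mus02}. Lemma~\ref{gen} is a variant of the global generation theorems of \cite{BMP+23,HLS22}. The relation $\sim$ was studied in \cite{Kee99,BCE+02}, and the gluing in Section~\ref{s:closed} follows the strategy of \cite{CT20}.

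\section{Preliminaries}\label{s:prelim}

\subsection{Pairs}
In a pair $(X,B)/U$, the scheme $U$ is integral, $X$ is normal and integral, $X\to U$ is projective and surjective, $B\geq0$, and $K_X+B$ is $\Qq$-Cartier. A \emph{log resolution} is a projective birational morphism $h:W\to X$ with $W$ regular, such that the union of the exceptional locus and the preimage of the support of $B$ is a simple normal crossing divisor. A \emph{contraction} is a projective morphism $g:Y\to Z$ with $g_*\OO_Y=\OO_Z$. Nef means nef on every fiber, and big means big on the generic fiber. We use Fujita vanishing over Noetherian rings \cite[Theorem~1.5]{Klr03}.

\subsection{Semi-ampleness}

\begin{thm}\label{charp}
Let $k$ be an uncountable algebraically closed field of characteristic $p>0$. All schemes below are of finite type over $k$.
\begin{enumerate}
\item \textup{\cite{Kee99}} A nef line bundle on a projective scheme is semi-ample if its restriction to its exceptional locus is. For a nef and big line bundle on a variety, this locus is a proper closed subset.
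\item \textup{\cite[Lemmas~2.11 and~2.13]{CT20}} Semi-ampleness descends along proper surjective morphisms with connected fibers, in particular along finite universal homeomorphisms.
\item \textup{\cite[Theorem~1.2]{CT20}} For a projective morphism, a line bundle which is semi-ample on every closed fiber is relatively semi-ample.
\item \textup{\cite[Theorem~6 and Corollary~48]{Kol12}} A finite set-theoretic equivalence relation on a projective scheme $T'$ has a quotient: a finite surjective morphism $T'\to T$ to a proper scheme whose fibers are the equivalence classes.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem~1.2]{Wit24}}]\label{wit}
Let $X\to U$ be proper with $U$ excellent. A line bundle on $X$ is semi-ample$/U$ if it is semi-ample$/U_{\Qq}$ on $X_{\Qq}$ and semi-ample on $X_u$ for every point $u\in U$ of positive residue characteristic.
\end{thm}

\subsection{Absolute integral closures}
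An \emph{alteration} is a projective, surjective, generically finite morphism from a normal integral scheme. We write $H^i_{\mm}$ for cohomology with supports in the closed fiber.

\begin{thm}\label{bhatt}
Let $(R,\mm)$ be a complete Noetherian local domain of residue characteristic $p>0$.
\begin{enumerate}
\item \textup{\cite{Bha20}, \cite[Theorem~C]{BMP+23}} Let $P$ be a big and semi-ample line bundle on an integral scheme $V$ proper over $R$. For $i<\dim V$, every class in $H^i_{\mm}(V,P^{-1})$ vanishes on some finite cover of $V$.
\item \textup{\cite{HH92,Bha20}} The $p$-adic completion of the absolute integral closure $R^+$ is a balanced big Cohen--Macaulay algebra. If $R$ is regular, it is therefore faithfully flat over $R$.
\item \textup{\cite[Lemma~4.8 and Corollary~4.13]{BMP+23}} Let $R$ be regular of dimension $d$, and let $\Theta\geq0$ be a $\Qq$-divisor on $\Spec R$. If a class in $H^d_{\mm}(R)$ vanishes in $H^d_{\mm}(V,\OO_V(\Theta))$ for an alteration $V$ on which $\Theta$ is Cartier, then it does so for a finite one.
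\end{enumerate}
\end{thm}

\subsection{Nef and abundant divisors}
The next lemma is well known; compare \cite[Proposition~2.1]{Kaw85} and \cite[Lemma~2.17]{CT20}.

\begin{lem}\label{struct}
Let $W$ be a normal integral scheme, projective and surjective over an excellent local domain $R$. Let $L$ be a nef and abundant Cartier divisor on $W$. Then there are a projective birational morphism $\pi:Y\to W$, a contraction $g:Y\to Z$ of normal projective $R$-schemes, and a nef and big $\Qq$-Cartier $\Qq$-divisor $N$ on $Z$, such that $\pi^*L\sim_{\Qq}g^*N$.
\end{lem}
\begin{proof}
Let $n$ be the dimension of the generic fiber, and $\kappa$ the Iitaka dimension of $L$ on it. Take $m$ such that the image of $|mL|$ has relative dimension $\kappa$. Resolving this system and taking the Stein factorization gives $\pi$ and $g$ with $m\pi^*L\sim g^*A+D$, where $A$ is ample and $D\geq0$. If $\kappa<n$ and $H$ is ample on $Y$, then on the generic fiber over $R$
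\[
0=(m\pi^*L)^{\kappa+1}H^{n-\kappa-1}\geq (g^*A)^{\kappa}\cdot m\pi^*L\cdot H^{n-\kappa-1}=(g^*A)^{\kappa}\cdot D\cdot H^{n-\kappa-1}.
\]
So $D$ does not dominate $Z$. This is also true if $\kappa=n$. After flattening and normalizing, $g$ is equidimensional and $A$ is nef and big.

The divisor $D$ is $g$-nef. Over a point of codimension one of $Z$, let $\lambda$ be the least number such that $\lambda$ times the fiber is at least $D$. The difference is effective, has nonpositive degree on curves in the fiber, and omits a component of that connected fiber. Hence it is zero. Thus $D$ is the pullback of a Weil $\Qq$-divisor $D_Z$ over the points of codimension one.

For $z\in Z$, intersecting hypersurfaces in $Y$ and normalizing a component gives a finite surjective morphism $Z'\to\Spec\OO_{Z,z}$ which factors through $Y$. The divisor $D|_{Z'}$ is principal, since $Z'$ is semilocal, and its norm is a positive multiple of $D_Z$. So $D_Z$ is $\Qq$-Cartier. By equidimensionality $D=g^*D_Z$. Take $N=(A+D_Z)/m$.
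\end{proof}

\section{Reduction to a complete local base}\label{s:red}

The main theorems will follow from this statement.

\begin{thm}\label{fibers}
Let $(X,B)/U$ be a klt pair which has a log resolution. Let $L$ be a nef$/U$ and abundant $\Qq$-Cartier $\Qq$-divisor such that $aL-(K_X+B)$ is nef$/U$ for some $a>0$. Then $L|_{X_u}$ is semi-ample for every $u\in U$ of positive residue characteristic.
\end{thm}

\begin{setup}\label{setup}
We consider the following data.
\begin{enumerate}
\item $(R,\mm,k)$ is a complete Noetherian local domain, and $k$ is uncountable and algebraically closed of characteristic $p>0$.
\item $(X,B)$ is a klt pair, projective and surjective over $R$, and $h:W\to X$ is a log resolution. We put $d=\dim W$ and write
\[
K_W+\Gamma=h^*(K_X+B)+F.
\]
Here $\Gamma$ has simple normal crossing support and coefficients in $[0,1)$, and $F\geq0$ is integral and $h$-exceptional.
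\item $L$ is the pullback to $W$ of a nef Cartier divisor on $X$, and $a$ is a positive integer such that $aL-h^*(K_X+B)$ is nef.
\item $\pi:Y\to W$, $g:Y\to Z$ and $N$ are as in Lemma~\ref{struct}, with $N$ Cartier, $\pi^*L\sim g^*N$ and $\dim Z>0$.
\end{enumerate}
\end{setup}

Every closed point of $W$ lies in the closed fiber $W_k$ and has a regular local ring of dimension $d$. A \emph{curve} will be an integral projective curve over $k$.

\begin{lem}\label{reduce}
If $L|_{W_k}$ is semi-ample in every instance of Set-up~\ref{setup}, then Theorem~\ref{fibers} holds.
\end{lem}
\begin{proof}
Let $k_0$ be the residue field of the image of $u$ in $\Spec\Lambda$, and choose an uncountable algebraically closed field $k\supset k_0$. If $\Lambda$ is a field, put $\Lambda'=k$. Otherwise let $\Lambda'$ be a complete discrete valuation ring with residue field $k$, dominating the localization of $\Lambda$ and having the same uniformizer. Since $k_0$ is perfect, $\Lambda\to\Lambda'$ is a regular morphism.

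By Theorem~\ref{charp}(3), it suffices to prove semi-ampleness on the fiber over a closed point $u'$ of $U_k$. Let $R'$ be the completed local ring of $U_{\Lambda'}$ at $u'$. The morphism $\Spec R'\to U$ is regular. Hence $X_{R'}$ is a disjoint union of normal integral schemes, each dominating a component $\Spec R$ of $\Spec R'$, and each inherits the hypotheses. Apply Lemma~\ref{struct} to the log resolution, and replace $L$ by a multiple. If $\dim Z=0$, then $L$ is torsion. Otherwise we are in Set-up~\ref{setup}, and semi-ampleness descends from $W_k$ to $X_k$ by Theorem~\ref{charp}(2).
\end{proof}

We work in Set-up~\ref{setup} until the end of Section~\ref{s:closed}.

\section{Stable sections}\label{s:stable}

Consider the filtered system of alterations $W'\to W$ whose function fields are embedded in a fixed algebraic closure of $K(W)$. We identify a $\Qq$-Cartier $\Qq$-divisor $P$ on one of them with all its pullbacks. It is Cartier on a cofinal subsystem, so we may put
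\[
\HH^i(P):=\varinjlim_{W'}H^i_{\mm}(W',\OO_{W'}(-P)).
\]
By Theorem~\ref{bhatt}(1),
\begin{equation}\label{van}
\HH^i(P)=0\quad\text{if $i<d$ and $P$ is big and semi-ample.}
\end{equation}
For a Cartier divisor $M$ on $W$, the modules $H^0(W,M)$ and $H^d_{\mm}(W,K_W-M)$ are Matlis dual.

\begin{defn}[cf.\ {\cite[Section~4]{BMP+23}}]
Let $\Theta\geq0$ be a $\Qq$-Cartier $\Qq$-divisor on an alteration of $W$. The submodule $\BB(M,\Theta)\subset H^0(W,M)$ is the annihilator of the kernel of the natural map
\[
H^d_{\mm}(W,K_W-M)\longrightarrow\HH^d(M-K_W-\Theta).
\]
\end{defn}

We write $1_G$ for the canonical section of an effective Cartier divisor $G$.

\begin{lem}\label{basic}
\begin{enumerate}
\item If $\Theta\leq\Theta'$, then $\BB(M,\Theta')\subset\BB(M,\Theta)$.
\item If $G\geq0$ is Cartier on $W$, then $1_G\cdot\BB(M-G,\Theta)\subset\BB(M,\Theta+G)$.
\item Let $D\geq0$ be a $\Qq$-divisor on $W$ and $x$ a closed point. Then $\ord_xs>\mult_xD-d$ for all $s\in\BB(M,D)$.
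\end{enumerate}
\end{lem}
\begin{proof}
Parts (1) and (2) follow from the definition. For (3), let $\mu:W'\to W$ be the blow-up of $x$ with exceptional divisor $S$, and put $e=\lfloor\mult_xD\rfloor$. The defining map factors through $H^d_{\mm}(W',\mu^*(K_W-M)+eS)$. Since $K_{W'}=\mu^*K_W+(d-1)S$, the dual of this module is $H^0(W',\mu^*M-(e-d+1)S)$. So $\ord_xs\geq e-d+1$.
\end{proof}

\begin{lem}\label{sum}
Let $D_1,\dots,D_r$ be linearly equivalent effective Cartier divisors on an alteration of $W$, with no common point. Let $0<\lambda<\lambda'$ be rational numbers such that $M-K_W-\Theta-\lambda'D_1$ is big and semi-ample. Then
\[
\BB(M,\Theta)=\sum_{\alpha}\BB\Big(M,\Theta+\sum_i\alpha_iD_i\Big),
\]
where $\alpha$ runs through a finite set of vectors in $\Qq_{\geq0}^r$ with $\sum\alpha_i=\lambda$.
\end{lem}
\begin{proof}
Put $P=M-K_W-\Theta$. As $D_1$ is semi-ample, $P-\mu D_1$ is big and semi-ample for rational $\mu\leq\lambda'$. Choose a positive integer $q$ with $q\lambda\in\mathbb Z$ and $\lambda+r/q\leq\lambda'$. Let $P'=P-\sum\beta_iD_i$ with $\beta_i\in\frac1q\mathbb Z_{\geq0}$ and $\sum\beta_i<\lambda$. On every sufficiently high alteration the $D_i/q$ are Cartier divisors with no common point, so the Koszul complex
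\[
0\to\OO(-P')\to\bigoplus_i\OO\big(-P'+\tfrac1qD_i\big)\to\bigoplus_{i<j}\OO\big(-P'+\tfrac1q(D_i+D_j)\big)\to\cdots
\]
is exact. By \eqref{van}, in the limit no term has cohomology with supports in degree less than $d$. By descending induction, the same holds for the kernels of the differentials. Therefore
\[
\HH^d(P')\longrightarrow\bigoplus_i\HH^d(P'-D_i/q)
\]
is injective. Applying this $q\lambda$ times shows that $\HH^d(P)\to\bigoplus_\alpha\HH^d(P-\sum\alpha_iD_i)$ is injective, where $\alpha_i\in\frac1q\mathbb Z_{\geq0}$ and $\sum\alpha_i=\lambda$. So the kernel defining $\BB(M,\Theta)$ is the intersection of the kernels defining the summands. Take annihilators.
\end{proof}

\begin{lem}\label{gen}
Let $E\geq0$ be a divisor and $H_0$ a very ample divisor on $W$. The following holds for every sufficiently small rational $\epsilon>0$. If $M$ is Cartier and $M-K_W-\Gamma-\epsilon E-2dH_0$ is nef, then $\BB(M,\Gamma+\epsilon E)$ generates $\OO_W(M)$.
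\end{lem}
\begin{proof}
Choose $n$ such that the coefficients of $\Gamma$ are at most $1-1/n$. Choose an integer $n'$ greater than $n\mult_yE$ for all closed points $y$, and let $\epsilon\leq1/n'$. Put $\Theta=\Gamma+\epsilon E$ and $P=M-K_W-\Theta$.

Fix a closed point $y$, and let $\sigma$ generate the socle of $H^d_y(W,K_W-M)$. Its image in $H^d_{\mm}(W,K_W-M)$ is the functional given by evaluation at $y$. So we must show that $\sigma$ has nonzero image in $\HH^d(P)$. Define $\HH^i_y$ in the same way as $\HH^i$, using supports in the fiber over $y$.

\emph{Step 1. The image of $\sigma$ in $\HH^d_y(P)$ is nonzero.} Let $O=\widehat{\OO}_{W,y}$. Choose a regular system of parameters $x_1,\dots,x_d$ such that $\Gamma$ is supported on $x_1\cdots x_d=0$, and let $e$ be an equation of $E$. Let $\mathcal B$ be the $p$-adic completion of $O^+$. If the image were zero, Theorem~\ref{bhatt}(2) and (3) would give
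\[
e^{1/n'}(x_1\cdots x_d)^{1-1/n}\in(x_1,\dots,x_d)\mathcal B.
\]
The ring $O'=O[x_1^{1/n},\dots,x_d^{1/n}]$ is regular, with maximal ideal
\[
\mathfrak n=\big((x_1,\dots,x_d)O':(x_1\cdots x_d)^{1-1/n}\big).
\]
Since $\mathcal B$ is faithfully flat over $O'$, we get $e^{1/n'}\in\mathfrak n\mathcal B$, and then $e\in\mathfrak n^{n'}$. But the order of $e$ in $O'$ is $n\mult_yE<n'$.

\emph{Step 2. The image of $\sigma$ in $\HH^d(P)$ is nonzero.} Let $\mu$ be the blow-up of $y$, with exceptional divisor $S$. The divisor $2\mu^*H_0-S$ is ample, so $P-dS$ is ample. On sufficiently high alterations consider
\[
0\to\OO(-P)\to\OO(-P+dS)\to\mathcal Q\to0,
\]
and let $Q$ be the limit of the groups $H^{d-1}(\mathcal Q)$. The sheaves $\mathcal Q$ are supported over $y$, so there is an exact sequence $Q\to\HH^d_y(P)\to\HH^d_y(P-dS)$. By \eqref{van}, the composite $Q\to\HH^d_y(P)\to\HH^d(P)$ is injective.

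The map from $H^d_y(W,K_W-M)$ to $H^d_S(\mu^*(K_W-M)+dS)$ is dual to the inclusion $\mm_yO\subset O$, so it kills $\sigma$. Thus $\sigma$ vanishes in $\HH^d_y(P-dS)$. Its image in $\HH^d_y(P)$ therefore comes from $Q$, and Step 1 finishes the proof.
\end{proof}

\section{Separating two points}\label{s:sep}

\begin{setup}\label{const}
In Set-up~\ref{setup}, we make the following choices, in this order.
\begin{enumerate}
\item $E_Z\geq0$ is a $\Qq$-Cartier $\Qq$-divisor on $Z$ such that $A:=N-E_Z$ is ample.
\item $E\geq0$ is a divisor on $W$ with $\pi^*E\geq g^*E_Z$.
\item $H_0$ is very ample on $W$, and $\epsilon\in(0,1)$ is as in Lemma~\ref{gen}.
\item $H'$ is an ample divisor on $W$ such that $H'+F-K_W-\Gamma-\epsilon E-2dH_0$ is nef.
\item $H$ is the pullback of a very ample divisor on $X$ such that $H\sim H'+G$ for a divisor $G\geq0$.
\item $f$ is an integer bounding the multiplicities of $F$ at closed points, and $b:=4(d+f+1)$.
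\end{enumerate}
\end{setup}

A positive integer $\ell$ is \emph{admissible} if $\ell\epsilon/2$ is an integer and $\ell\epsilon E_Z/2$ is Cartier. For admissible $\ell$ and a positive integer $c$, pullback and multiplication by $1_{\ell\epsilon E_Z}$ give an inclusion
\[
\mathcal H_{\ell,c}:=H^0(Z,\ell(cN-\epsilon E_Z))\subset H^0(W,\ell cL).
\]

\begin{defn}\label{omega}
For $x\in W(k)$, let $\mathcal H_{\ell,c}(x)\subset\mathcal H_{\ell,c}$ consist of the elements which vanish to order at least $b\ell$ at $x$ as sections of $\ell cL$. Let $\Bs_{\ell,c}(x)\subset Z$ be their common zero set as sections of $\ell(cN-\epsilon E_Z)$. Put
\[
\Omega_{\ell,c}:=\{(x,y)\in W(k)\times W(k)\mid \Bs_{\ell,c}(x)\cap\Bs_{\ell,c}(y)=\emptyset\}.
\]
\end{defn}

\subsection{The induction}
This is the main step of the paper.

\begin{prop}\label{key}
Let $(x,y)\in\Omega_{\ell,c}$. For every $m\geq0$ there is a section $s_m\in H^0(W,m(a+c)L+H)$ such that
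\[
\ord_ys_m\leq\mult_yG\quad\text{and}\quad\ord_xs_m\geq m-\mult_yG.
\]
\end{prop}
\begin{proof}
Put $w=\ord_x+\ord_y$ on sections, and $w=\mult_x+\mult_y$ on $\Qq$-divisors of $W$. Let $M_m=m(a+c)L+H$. Let $\fa_m\subset\OO_W$ be the base ideal of the set of sections $s$ of $M_m$ with $w(s)\geq m$. It is enough to prove
\begin{equation}\label{ind}
\fa_m\supset\OO_W(-G)
\end{equation}
for all $m$, since then one of these sections has order at most $\mult_yG$ at $y$. For $m=0$ this holds because $H$ is base point free. Assume \eqref{ind} for $m$.

Choose finitely many nonzero sections $t_j$ of $M_m$ with $w(t_j)\geq m$ which generate $\fa_m\otimes\OO_W(M_m)$. Pass to a higher normal model of $Y$ on which $\fa_m$ generates $\OO(-G')$ for a Cartier divisor $G'$. Then $0\leq G'\leq G$, and the effective divisors $T_j:=\dv t_j-G'$ have no common point. Since $(x,y)\in\Omega_{\ell,c}$, there are finitely many sections $u_i$ of $\ell cL$ with $w(u_i)\geq b\ell$ such that the effective divisors $U_i:=\dv u_i-\ell\epsilon g^*E_Z$ have no common point.

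Put $\eta=1/(2m+4)$, $M=M_{m+1}+F$, and
\[
\Theta_0=\Gamma+\epsilon g^*E_Z+(1-\eta)G'+\eta G.
\]
We have $\Theta_0\leq\Gamma+\epsilon E+G$. By Lemma~\ref{basic},
\[
\BB(M,\Theta_0)\supset1_G\cdot\BB(M-G,\Gamma+\epsilon E).
\]
Lemma~\ref{gen} applies to $M-G\sim(m+1)(a+c)L+H'+F$. Hence the base ideal of $\BB(M,\Theta_0)$ contains $\OO_W(-G)$.

On the other hand,
\[
M-K_W-\Theta_0\sim_{\Qq}(1-\eta)T_1+\tfrac1\ell U_1+Q,\qquad Q:=\eta(M_m-G)+aL-h^*(K_X+B).
\]
The divisor $Q$ is ample on $W$, so its pullbacks are big and semi-ample. Apply Lemma~\ref{sum} to the $T_j$ with $(\lambda,\lambda')=(1-2\eta,1-\eta)$. Then apply it to each summand and the $U_i$, with $(\lambda,\lambda')=(\frac1{2\ell},\frac1\ell)$. This writes $\BB(M,\Theta_0)$ as a sum of modules $\BB(M,\Theta)$ with
\[
\Theta=\Theta_0+\sum\beta_jT_j+\sum\alpha_iU_i,\qquad\sum\beta_j=1-2\eta,\qquad\sum\alpha_i=\frac1{2\ell}.
\]
Such a $\Theta$ is at least $D:=\sum\beta_j\dv t_j+\sum\alpha_i\dv u_i$. This is a $\Qq$-divisor on $W$ with
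\[
w(D)\geq(1-2\eta)m+b/2\geq m-1+b/2.
\]
By Lemma~\ref{basic}(1) and (3), every $s\in\BB(M,\Theta)$ satisfies
\[
w(s)\geq m-1+b/2-2d=m+1+2f.
\]
Since $M_{m+1}$ is pulled back from $X$ and $F$ is exceptional, $s=1_F\cdot s'$ for a section $s'$ of $M_{m+1}$. Then $w(s')\geq m+1$. So the base ideal of $\BB(M,\Theta_0)$ is contained in $\fa_{m+1}$, which proves \eqref{ind} for $m+1$.
\end{proof}

\subsection{The sets \texorpdfstring{$\Omega_{\ell,c}$}{Omega}}
A curve $C$ is \emph{$L$-trivial} if $L\cdot C=0$. For $x,y\in W(k)$, write $x\sim y$ if $x=y$ or if they are joined by a connected chain of $L$-trivial curves.

\begin{lem}\label{barrier}
If $x\not\sim y$, then $(x,y)\in\Omega_{\ell,c}$ for some $\ell$ and $c$.
\end{lem}
\begin{proof}
Let $v$ be the restriction of the valuation $\ord_x$ to $K(Z)$. Its center lies in $g(\pi^{-1}(x))$. Put $A'=\epsilon A/2$. For admissible $\ell$ and integers $t\geq0$, put
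\[
\mathcal M_{\ell,t}=\{u\in H^0(Z,\ell A'+tN)\mid v(u)\geq b\ell\}.
\]
After multiplication by $1_{\ell\epsilon E_Z/2}$, a section of $\ell A'+tN$ is a section of a line bundle on $W$. The condition $v(u)\geq b\ell$ then says that it vanishes at $x$ to an order which is independent of $t$. So for fixed $\ell$ the colength of $\mathcal M_{\ell,t}$ is bounded independently of $t$. Let $\Sigma\subset Z$ be the intersection of the base loci of all the $\mathcal M_{\ell,t}$.

\emph{Step 1. The set $\Sigma$ lies in $Z_k$, and every curve in $\Sigma$ is $N$-trivial.} Otherwise $\Sigma$ contains an integral closed subscheme $V$ which either is not contained in $Z_k$, or is a curve with $N\cdot V>0$. By Fujita vanishing there is an admissible $\ell$ such that
\[
H^0(Z,\ell A'+tN)\to H^0(V,\ell A'+tN)
\]
is surjective for all $t\geq0$, with nonzero target. The length of the target is infinite in the first case and tends to infinity with $t$ in the second. But the kernel contains $\mathcal M_{\ell,t}$, a contradiction.

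\emph{Step 2. We remove all but one connected component of $\Sigma$.} The $j$-th power of an element of $\mathcal M_{\ell,t}$ lies in $\mathcal M_{j\ell,jt}$. Hence $\Sigma$ is the intersection of the base loci of finitely many modules $\mathcal M_{\ell_0,t_i}$ with the same $\ell_0$. Let $\fa$ be the sum of their base ideals. It is nonzero by Step 1, because $N$ is big and $\dim Z>0$, and $v(\fa)\geq b\ell_0$. Let $\Sigma_x$ be the connected component of $\Sigma$ containing the center of $v$. Let $\fa_0$ be the ideal which equals $\fa$ near $\Sigma_x$ and is trivial elsewhere. On its blow-up $Z'$ write $\fa_0\OO_{Z'}=\OO_{Z'}(-D)$.

Let $c\geq\epsilon+\max t_i/\ell_0$ be an integer, and put $P=A'+(c-\epsilon)N$. We claim that $P-D/\ell_0$ is nef on $Z'$. A curve lying over $\Sigma\setminus\Sigma_x$ is disjoint from $D$. At the generic point of any other curve, some element of some $\mathcal M_{\ell_0,t_i}$ generates $\OO_{Z'}(-D)$. So $\ell_0A'+t_iN-D$ has nonnegative degree on that curve, and the claim follows. For small $\theta>0$ the divisor $A'-\theta D/\ell_0$ is ample. Therefore
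\[
cN-\epsilon E_Z-D/\ell_0=(1-\theta)(P-D/\ell_0)+\theta P+(A'-\theta D/\ell_0)
\]
is ample on $Z'$. For sufficiently divisible $\ell$, the sections of $\ell$ times this divisor descend to the normal scheme $Z$. They have $v\geq b\ell$ and no common zero outside $\Sigma_x$. So $\Bs_{\ell,c}(x)\subset\Sigma_x$.

\emph{Step 3.} Construct $\Sigma_y$ in the same way, and choose $c$ and $\ell$ which work for both points. The morphism $g$ has connected fibers. So $\pi(g^{-1}(\Sigma_x))$ is a connected closed subset of $W_k$ which contains $x$, and all its curves are $L$-trivial. The same holds for $y$. As $x\not\sim y$, these two sets are disjoint. Hence $\Sigma_x\cap\Sigma_y=\emptyset$.
\end{proof}

\begin{lem}\label{constr}
Each $\Omega_{\ell,c}$ is constructible in $W(k)\times W(k)$.
\end{lem}
\begin{proof}
By Chevalley's theorem, it suffices to show that the set of $(x,z)\in W(k)\times Z(k)$ with $z\in\Bs_{\ell,c}(x)$ is constructible. By Noetherian induction we may let $x$ vary in a smooth affine locally closed subvariety $V\subset W_k$, and we are free to shrink $V$.

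Put $n=b\ell$ and $R_n=R/\mm^n$. Lift $V$ to a smooth $R_n$-algebra $\widetilde R$. Let $I$ be the ideal of the diagonally embedded $V$ in $W\times_R\Spec\widetilde R$. We obtain a map of finite $\widetilde R$-modules
\[
\rho:\mathcal H_{\ell,c}\otimes_R\widetilde R\longrightarrow H^0\big(\OO(\ell cL)\otimes\OO/I^n\big).
\]
Each $x\in V(k)$ lifts to an $R_n$-algebra homomorphism $\widetilde R\to R_n$. The base change of $\rho$ along it is the map $\mathcal H_{\ell,c}/\mm^n\mathcal H_{\ell,c}\to\OO(\ell cL)\otimes\OO_W/\mm_x^n$, whose kernel is $\mathcal H_{\ell,c}(x)/\mm^n\mathcal H_{\ell,c}$.

After shrinking $V$, the graded pieces of the $\mm$-adic filtration on $\operatorname{coker}\rho$ are free over $\widetilde R/\mm\widetilde R$. As $\widetilde R$ is flat over $R_n$,
\[
\operatorname{Tor}_1^{\widetilde R}(\widetilde R/\mm\widetilde R,R_n)=\operatorname{Tor}_1^{R_n}(k,R_n)=0.
\]
So $\operatorname{Tor}_1^{\widetilde R}(\operatorname{coker}\rho,R_n)=0$, and $\ker\rho$ surjects onto the kernel of the base change. The elements of $\ker\rho$ restrict to sections of a line bundle on $V\times Z_k$. Their common zero set is the required set over $V$.
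\end{proof}

\section{The equivalence relation}\label{s:equiv}

\begin{lem}\label{prop}
Let $M$ be a Cartier divisor on $W$, and let $s_j\in H^0(W,n_jL+M)$ be nonzero sections, where $n_j\geq0$. Let $y\in W(k)$ be a point at which the orders $\ord_ys_j$ are bounded.
\begin{enumerate}
\item If $x$ and $y$ lie on a curve $C$, then $\mult_xC\cdot\ord_xs_j\leq n_jL\cdot C+O(1)$.
\item If $x\sim y$, then the orders $\ord_xs_j$ are bounded.
\end{enumerate}
\end{lem}
\begin{proof}
Let $I$ be the ideal of $C$. Since $W$ is regular, the symbolic power $I^{(i)}$ is contained in $\mm_y^i$ \cite[(38.3)]{Nag62}. So the orders of the $s_j$ at the generic point of $C$ are bounded, and we may assume that they all equal $i$.

The sheaf $I^{(i)}/I^{(i+1)}$ is torsion-free on $C$. Embed it in $\OO_C(D)^{\oplus e}$ for a Cartier divisor $D$. Some component of the image of $s_j$ is a nonzero section $\bar s_j$ of $(n_jL+M)|_C+D$. By the Artin--Rees lemma there is $r_0$ such that $I^{(i)}\cap\mm_x^r\subset\mm_x^{r-r_0}I^{(i)}$ for all $r\geq r_0$. So $\bar s_j$ lies in the $(\ord_xs_j-r_0)$-th power of $\mm_x$ whenever this exponent is nonnegative. Taking degrees gives (1). Part (2) follows by applying (1) along a chain.
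\end{proof}

\begin{thm}\label{closed}
In Set-up~\ref{setup} the following hold.
\begin{enumerate}
\item The relation $\sim$ is Zariski closed in $W(k)\times W(k)$.
\item Every curve contained in an equivalence class is $L$-trivial.
\item There is $\delta>0$ such that $L\cdot C\geq\delta\mult_xC$ for every curve $C$ with $L\cdot C>0$ and every $x\in C(k)$.
\end{enumerate}
\end{thm}
\begin{proof}
By Proposition~\ref{key} and Lemma~\ref{prop}(2), no $\Omega_{\ell,c}$ contains an equivalent pair. By Lemma~\ref{barrier}, the union of the $\Omega_{\ell,c}$ is therefore the complement of $\sim$.

The relation $\sim$ is a countable union of closed sets. Indeed, consider the closure in the Hilbert scheme of $W_k$ of the points representing connected reduced unions of $L$-trivial curves. It has countably many irreducible components, each projective. Every member is connected and has $L$-degree zero, so its components are $L$-trivial by nefness. For each irreducible component, the pairs of points on a common member form a closed set.

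By Lemma~\ref{constr}, $W(k)\times W(k)$ is now covered by countably many constructible sets. Since $k$ is uncountable, finitely many of them cover, by Noetherian induction. This proves (1). It also gives $c_0$ such that every inequivalent pair lies in some $\Omega_{\ell,c}$ with $c\leq c_0$.

Let $L\cdot C>0$ and $x\in C(k)$. By Fujita vanishing there is $M$ such that $H^0(W,nL+M)\to H^0(C,nL+M)$ is surjective for all $n\geq0$. The dimension of the target tends to infinity. Hence there are sections $s_j\in H^0(W,n_jL+M)$ with $\ord_xs_j\geq j$ and $s_j|_C\neq0$. Choose $y\in C(k)$ at which no $s_j$ vanishes. Lemma~\ref{prop}(2) gives $x\not\sim y$, which proves (2).

Finally, $(x,y)\in\Omega_{\ell,c}$ for some $c\leq c_0$. Apply Lemma~\ref{prop}(1) to the sections of Proposition~\ref{key}, divide by $m$, and let $m\to\infty$. We get $(a+c)L\cdot C\geq\mult_xC$. Take $\delta=1/(a+c_0)$.
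\end{proof}

For a scheme mapping to $W_k$, we also write $L$ for the pullback of $L$.

\begin{lem}\label{big}
Let $V\to W_k$ be a morphism from a projective $k$-variety of dimension $n\geq1$. If some $v\in V(k)$ lies on no $L$-trivial curve of $V$, then $L^n\cdot V>0$.
\end{lem}
\begin{proof}
Let $x$ be the image of $v$. A curve $C'\ni v$ maps with some degree $e$ onto a curve $C$ with $L\cdot C>0$. So
\[
L\cdot C'\geq\delta e\mult_xC\geq\delta\mult_vC'.
\]
The Seshadri constant of $L$ at $v$ is thus at least $\delta$, and $L^n\cdot V\geq\delta^n\mult_vV$.
\end{proof}

\begin{prop}\label{torsion}
Let $T\subset W_k$ be an equivalence class with its reduced structure. Then $L|_T$ is torsion.
\end{prop}
\begin{proof}
Form the bundles $\PP(\OO\oplus\OO(L))$ over $X$, $W$ and $Y$, and $\PP(\OO\oplus\OO(N))$ over $Z$. Write $\PP$ for the bundle over $W$ and $\xi$ for the tautological class, which is nef. Put $\widehat L=\xi+L$. The divisor $\xi+N$ is nef and big. If $(\widehat X,\widehat B)$ is the pulled back pair, then the pullback to $\PP$ of $K_{\widehat X}+\widehat B$ is $-2\xi+L+h^*(K_X+B)$. Subtracting it from $(a+1)\widehat L$ leaves
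\[
(a+3)\xi+aL-h^*(K_X+B),
\]
which is nef. So these bundles form another instance of Set-up~\ref{setup}. Theorem~\ref{closed} and Lemma~\ref{big} apply to $\widehat L$.

The bundle $\PP$ has two disjoint sections, of classes $\xi$ and $\xi-L$. Their complement $\PP^\circ$ is the $\mathbb G_m$-torsor of $L$. An $\widehat L$-trivial curve has degree zero against both $\xi$ and $L$. So it lies in one of the two sections or in $\PP^\circ$.

Let $\widehat T$ be the $\widehat L$-class of a point of $\PP^\circ$ over $T$. It is projective and contained in $\PP^\circ$, so it is finite over $W_k$. Its image lies in $T$. If $C\subset T$ is a curve, then $\widehat L^2\cdot\PP_C=0$. By Lemma~\ref{big}, every point of $\PP_C$ lies on an $\widehat L$-trivial curve in $\PP_C$, and such a curve dominates $C$. Hence chains of curves in $T$ lift, and $\widehat T\to T$ is surjective.

The group $k^\times$ permutes the $\widehat L$-classes. The stabilizer of $\widehat T$ therefore acts simply transitively on each fiber of $\widehat T\to T$, so it is the group of $n$-th roots of unity for some $n$. Let $T'$ be the image of $\widehat T$ under the $n$-th power map to the torsor of $nL$. Then $T'\to T$ is finite and bijective, hence a universal homeomorphism, and $nL$ is trivial on $T'$. By Theorem~\ref{charp}(2), $L|_T$ is semi-ample. It is numerically trivial by Theorem~\ref{closed}(2), so it is torsion.
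\end{proof}

\section{Semi-ampleness on the closed fiber}\label{s:closed}

Two points on schemes over $W_k$ are called equivalent if their images in $W_k$ are.

\begin{lem}\label{glue}
Let $S'\to S\to W_k$ be morphisms of projective $k$-schemes, with $S$ and $S'$ reduced. Assume that $L|_{S'}$ is semi-ample, and that every closed point of $S$ is equivalent to a closed point of $S'$. Then $L|_S$ is semi-ample.
\end{lem}
\begin{proof}
Let $S'\to T'$ be the contraction defined by $L$. Its fibers are connected and $L$ is numerically trivial on them, so each consists of equivalent points. Thus $\sim$ induces an equivalence relation on $T'$. By Theorem~\ref{closed}(1) and (2), this relation is closed and has finite classes. Let $T'\to T$ be the quotient given by Theorem~\ref{charp}(4).

Let $S_1\subset S\times T$ be the reduced image of the closed set $\{(s,s')\in S\times S'\mid s\sim s'\}$. The morphism $S_1\to S$ is proper and bijective, so it is a finite universal homeomorphism. Two points of $S_1$ have the same image in $T$ exactly when they are equivalent. By Proposition~\ref{torsion} and Theorem~\ref{charp}(2) and (3), $L|_{S_1}$ is semi-ample over $T$. It is also numerically trivial over $T$. So if $S_1\to T_1\to T$ is the Stein factorization, a multiple of $L|_{S_1}$ is the pullback of a line bundle $L_1$ on $T_1$.

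Let $V_1\subset T_1$ be a subvariety of positive dimension. Choose a subvariety $V\subset S_1$ which maps onto $V_1$ and is generically finite over it. Every $L$-trivial curve of $S_1$ is contracted in $T_1$, so a general point of $V$ lies on no such curve in $V$. By Lemma~\ref{big}, $L_1^{\dim V_1}\cdot V_1>0$. Hence $L_1$ is ample by the Nakai--Moishezon criterion. So $L|_{S_1}$ is semi-ample, and Theorem~\ref{charp}(2) applies.
\end{proof}

\begin{thm}\label{sa}
In Set-up~\ref{setup}, $L|_{W_k}$ is semi-ample.
\end{thm}
\begin{proof}
By Theorem~\ref{charp}(2), it suffices to prove that $L|_S$ is semi-ample for every reduced closed subscheme $S\subset W_k$. We use induction on $n=\dim S$, the case $n=0$ being clear. Lemma~\ref{glue}, applied to the disjoint union of the components of $S$, allows us to assume that $S$ is integral.

If $L^n\cdot S>0$, we conclude by Theorem~\ref{charp}(1) and induction. If $L^n\cdot S=0$, then by Lemma~\ref{big} every closed point of $S$ lies on an $L$-trivial curve in $S$. This curve meets the support $S'$ of a fixed effective ample divisor on $S$. The divisor $L|_{S'}$ is semi-ample by induction, and Lemma~\ref{glue} applies.
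\end{proof}

\section{Proof of the main theorems}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{fibers}]
Combine Lemma~\ref{reduce} and Theorem~\ref{sa}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Theorem~\ref{fibers}, with $L=K_X+B$ and $a=1$, gives semi-ampleness on all fibers of positive characteristic. If $X_{\Qq}\neq\emptyset$, then $X_{\Qq}\to U_{\Qq}$ is a projective morphism of varieties over a field of characteristic zero. On it, the nef and abundant klt adjoint divisor $K_X+B$ is relatively semi-ample by Kawamata's theorem \cite[Theorem~1.1]{Fuj11}. Apply Theorem~\ref{wit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
The components of the geometric generic fiber of $X\to U$ are projective klt pairs in characteristic zero with nef log canonical divisor. The main theorem of \cite{Ope26} states that a nef log canonical divisor of a projective lc pair with rational boundary, over an algebraically closed field of characteristic zero, is semi-ample. So $K_X+B$ is abundant, and Theorem~\ref{main2} applies.
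\end{proof}

\begin{proof}[Proof of Corollary~\ref{lift}]
Let $X$ be the lift. It is regular, and $K_X$ is relatively nef because it is nef on the closed fiber. By Theorem~\ref{main1}, $K_X$ is semi-ample. Hence so is $K_{X_0}=K_X|_{X_0}$.
\end{proof}

\section{Applications}\label{s:app}

The results of this section do not use \cite{Ope26}.

\subsection{Mixed characteristic}

\begin{cor}
Theorem~\ref{main1} holds independently of \cite{Ope26} if the generic fiber of $X\to U$ has dimension at most three, or if it has dimension four and $K_X+B$ has nonnegative Iitaka dimension on it.
\end{cor}
\begin{proof}
The divisor $K_X+B$ is abundant, by \cite{KMM94} in the first case and by \cite{Liu26} in the second. Apply Theorem~\ref{main2}.
\end{proof}

\begin{cor}[Base point free theorem]
Let $(X,B)/U$ be a klt pair of mixed characteristic which has a log resolution. Let $L$ be a nef$/U$ $\Qq$-Cartier $\Qq$-divisor such that $L-(K_X+B)$ is nef and big$/U$. Then $L$ is semi-ample$/U$.
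\end{cor}
\begin{proof}
By the base point free theorem in characteristic zero, $L|_{X_{\Qq}}$ is semi-ample$/U_{\Qq}$. In particular $L$ is abundant. Apply Theorems~\ref{fibers} and~\ref{wit}.
\end{proof}

\subsection{Varieties of large Kodaira dimension}
No lift is needed in the following case.

\begin{cor}
Let $X$ be a smooth projective variety of dimension $n\geq2$ over an algebraically closed field of characteristic $p>0$. If $K_X$ is nef and $\kappa(X)\geq n-2$, then $K_X$ is semi-ample.
\end{cor}
\begin{proof}
As at the start of the proof of Lemma~\ref{struct}, write $m\pi^*K_X\sim g^*A+D$, where $\dim Z=\kappa(X)$, $A$ is ample and $D\geq0$. The generic fiber $S$ of $g$ has dimension at most two, so we may assume that it is regular. The divisor $K_Y-\pi^*K_X$ is effective and exceptional. Hence $\kappa(K_Y)=\dim Z$, and $mK_Y-g^*A$ is linearly equivalent to an effective divisor. This forces $\kappa(K_S)=0$.

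By the minimal model program and abundance for surfaces over arbitrary fields \cite{Tan18,Tan20}, or by a degree computation if $\dim S\leq1$, the divisor $K_S$ is $\Qq$-linearly equivalent to an effective divisor which is exceptional for a birational morphism. So the nef divisor $\pi^*K_X|_S\leq K_S$ is numerically trivial, and $D$ does not dominate $Z$. Then $g^*A+D$ is bounded above by the pullback of an ample divisor on $Z$, which gives $\nu(K_X)\leq\dim Z$. Apply Theorem~\ref{main2}.
\end{proof}

\section{Final remarks}\label{s:final}

\begin{rem}
For a smooth minimal variety in characteristic $p$, the remaining part of Conjecture~\ref{conj} is the equality $\kappa=\nu$, which includes nonvanishing. Our method does not address it: abundance is needed to obtain the ample divisor $A$ of Set-up~\ref{const}.
\end{rem}

\begin{rem}
The klt hypothesis is used in Lemma~\ref{gen}, to absorb $\epsilon E$. For an lc pair with a boundary component of coefficient one in characteristic $p$, abundance in mixed characteristic would imply, by adjunction, abundance on that component. So the lc case meets the problem of the previous remark.
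\end{rem}

\begin{rem}
No resolution of $Y$, of $Z$, or of any base ideal is used. It would be interesting to remove the one log resolution that we assume.
\end{rem}

\end{document}
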